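\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\def\R{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\e{\varepsilon}
\def\g{\gamma}
\def\l{\lambda}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gagliardo--Nirenberg inequalities for differential operators]{Gagliardo--Nirenberg type inequalities for differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all homogeneous differential operators $A(D)$ and all exponents for which a Lorentz norm of a function $f$ is bounded by a geometric mean of a Lorentz norm of $A(D)f$ and a Besov norm of $f$ of negative order. When $A(D)f$ is measured in $L^1$, the answer depends on one integer attached to the symbol. This extends and completes a theorem of Kolyada and P\'erez L\'azaro. The main tool is a Fourier estimate for nonnegative measures with spectrum in an algebraic cone. It also gives the conjectured sharp lower bound for the Hausdorff dimension of measures satisfying a linear differential constraint.
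\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is Gagliardo--Nirenberg inequalities in which the derivatives of a function enter only through a given differential operator.

The Sobolev inequality $\|f\|_{n/(n-1)}\le c\|\nabla f\|_1$ can be sharpened with the help of a Besov norm of negative order. This was found by wavelet methods in \cite{CMO,CDPX,CDDD}. Ledoux \cite{Led} gave a heat kernel proof, which yields
\begin{equation}\label{ledoux}
\|f\|_p\le c\|\nabla f\|_1^{1/p}\|f\|_{\dot B^{-1/(p-1)}_{\infty,\infty}}^{1-1/p},\qquad 1<p<\infty.
\end{equation}
Kolyada and P\'erez L\'azaro passed to Lorentz norms and derivatives of any order $r$. Let
\begin{equation}\label{param}
s<0,\qquad \theta=\frac r{r-s},\qquad \frac1p=\frac{1-\theta}{p_1}+\frac\theta{p_2}.
\end{equation}
Their main result \cite[Theorem 4.1]{KP} is the estimate
\begin{equation}\label{KP}
\|f\|_{p,q}\le c\Big\|\sum_{|\alpha|=r}|D^\alpha f|\Big\|_{p_1,q_1}^{1-\theta}\|f\|_{\dot B^s_{p_2,q_2}}^\theta,
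\qquad \frac1q=\frac{1-\theta}{q_1}+\frac\theta{q_2}.
\end{equation}
Here $1\le p_i,q_i\le\infty$, $p_1\ne p_2$, $q_1=1$ if $p_1=1$, and $q_i=\infty$ if $p_i=\infty$. For later work on Lorentz, fractional and anisotropic versions see \cite{BKO,Chen}.

The delicate case of \eqref{KP} is $p_1=1$. In this case it matters which derivatives are controlled. Indeed, let
$$A(D)=\sum_{|\alpha|=r}A_\alpha D^\alpha$$
be an operator from $V$-valued to $E$-valued functions, where $V,E$ are finite-dimensional Euclidean spaces. It is \emph{elliptic} if the symbol $A(\xi)=\sum A_\alpha\xi^\alpha$ is injective for $\xi\in\R^n\setminus\{0\}$. By Ornstein's theorem \cite{Orn}, even for elliptic operators $\|A(D)f\|_1$ does not in general control the $L^1$ norms of all derivatives of order $r$. Nevertheless, Van Schaftingen \cite{VS} proved that the Sobolev inequality survives if $A$ is elliptic and \emph{canceling}, that is, $\bigcap_{\xi\ne0}A(\xi)V=\{0\}$. Stolyarov \cite{St1,St3} obtained the corresponding embeddings into Lorentz and Besov spaces. As far as we know, the analogues of \eqref{ledoux} and \eqref{KP} for such operators were not known. The proofs in \cite{CDDD,Led,KP} use the coarea formula or truncations, and these tools are not available for a general $A$.

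We characterize the validity of the inequality
\begin{equation}\label{main}
\|f\|_{p,q}\le c\|A(D)f\|_{p_1,q_1}^{1-\theta}\|f\|_{\dot B^s_{p_2,q_2}}^\theta .
\end{equation}
Set
$$
m(A)=\max\Big\{\dim H:\ H\text{ is a subspace of }\R^n,\ \bigcap_{\xi\in H\setminus\{0\}}A(\xi)V\ne\{0\}\Big\}.
$$
Thus $A$ is canceling exactly when $m(A)<n$. Our main result, Theorem \ref{tmain}, states the following for $1=p_1=q_1<p_2$. Inequality \eqref{main} holds if and only if $A$ is elliptic and
$$
\frac1q\le
\begin{cases}
1-\theta+\theta/q_2&\text{when }(r-s)p_2'>m(A),\\
\theta/q_2&\text{when }(r-s)p_2'\le m(A).
\end{cases}
$$
The theorem also gives necessary and sufficient conditions for the other values of $p_1,p_2$, including the case $p_1=p_2$, which is excluded in \eqref{KP}.

In particular, \eqref{KP} remains true in its whole range, with $A(D)f$ in place of all the derivatives, exactly for the elliptic operators with $m(A)\le r$. Examples are the symmetric gradient and the system of pure derivatives $(D_1^r,\dots,D_n^r)$. Further, for $1<p<\infty$ the inequality
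\begin{equation}\label{ledouxA}
\|f\|_p\le c\|A(D)f\|_1^{1/p}\|f\|_{\dot B^{-r/(p-1)}_{\infty,\infty}}^{1-1/p}
\end{equation}
holds if and only if $A$ is elliptic and $rp'>m(A)$. For $p=n/(n-r)$ this refines the Sobolev inequality for every elliptic canceling operator of order $r<n$.

The threshold $m(A)$ is related to the question of how singular a measure can be if it satisfies a linear differential equation. This question goes back to Roginskaya and Wojciechowski \cite{RW}. Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR} proved a lower bound for the Hausdorff dimension, which is sharp for first order systems and for scalar equations of second order. They conjectured that the least dimension is always that of a measure carried by a linear subspace \cite[Conjecture 1.6]{ADHR}; the same question was raised by Rai\c t\u a. For further results and discussion see \cite{Ay,St2,SS,DGPR}. Our estimates prove this conjecture (Theorem \ref{tdim}).

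Section 2 fixes the notation and lists the results that we quote. Sections 3 and 4 contain auxiliary propositions on nonnegative and on vector measures, respectively. The Gagliardo--Nirenberg inequalities are proved in Section 5, and the dimension estimate in Section 6.

The main new ingredient is Theorem \ref{tpos}, an $L^2$ estimate for the Fourier transform of a nonnegative measure with spectrum in an algebraic cone. We prove it by induction on the dimension. The iteration over scales in this proof is modeled on Guth's argument \cite{Guth} for the multilinear Kakeya inequality; projections of constrained measures were used in \cite{ADHR,St2}. To pass to vector measures we use an idea of Stolyarov \cite{St1}, which originates in \cite{ASW}. The $L^1$ norms of the heat extension telescope, and where they are almost constant the measure is close to a nonnegative measure times a fixed vector.

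\section{Definitions and basic properties}

We denote by $B(x,R)$ the closed ball, and set $B_R=B(0,R)$. The support of the Fourier transform $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ is denoted by $\spec f$. The total variation of a measure is $\|\mu\|$. For a kernel $\chi$ on $\R^n$ we write $\chi_a(x)=a^{-n}\chi(x/a)$.

In each dimension we fix an even Schwartz function $\phi\ge0$ such that
$$
\int\phi=1,\qquad \spec\phi\subset B_1,\qquad \min_{B_2}\phi>0,\qquad \min_{B_{1/2}}\hat\phi>0 .
$$
One can take the square of the Fourier transform of a radial bump function which is positive exactly for $|\xi|<1/2$.

As usual, $f^*$ is the non-increasing rearrangement of $|f|$, $f^{**}(t)=t^{-1}\int_0^tf^*$, and $\|f\|_{p,q}$ is the norm of $t^{1/p}f^*(t)$ in $L^q(dt/t)$. For $1<p<\infty$ one can replace $f^*$ by $f^{**}$. Let $\mathcal X$ be the class of all $f\in L^1+L^\infty$ such that the sets $\{|f|>y\}$, $y>0$, have finite measure.

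Let $P_h=e^{h\Delta}$ be the heat semigroup and $Q_h=h^r\partial_h^rP_h$, where $r\in\NN$ is fixed. As in \cite{KP}, we use thermic norms. For $s<0$ and $0<t\le r$ we set
$$
\|f\|_{\dot B^s_{p,q}}=\big\|h^{-s/2}\|P_hf\|_p\big\|_{L^q(dh/h)},\qquad
\|f\|_{\dot B^t_{p,q}}=\big\|h^{-t/2}\|Q_hf\|_p\big\|_{L^q(dh/h)},
$$
$$
\|f\|_{\dot F^t_{p,q;\infty}}=\big\|\sup_{h>0}h^{-t/2}|Q_hf|\big\|_{p,q}.
$$
Note that $\|Q_hf\|_p\le c\|P_{h/2}f\|_p$.

We shall use the following results from \cite{KP}. Let $f\in\mathcal X$. Then $f=c_r\int_0^\infty Q_hf\,dh/h$ almost everywhere \cite[Lemma 5.4]{KP}. Further, let $1\le p_i,q_i\le\infty$, $\eta=t/(t-s)$, and
$$
\frac1p=\frac{1-\eta}{p_1}+\frac\eta{p_2},\qquad \frac1q=\frac{1-\eta}{q_1}+\frac\eta{q_2}.
$$
If $p_1\ne p_2$, then \cite[Theorem 6.3]{KP}
\begin{equation}\label{BB}
\|f\|_{p,q}\le c\|f\|_{\dot B^t_{p_1,q_1}}^{1-\eta}\|f\|_{\dot B^s_{p_2,q_2}}^\eta .
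\end{equation}
If $p_1<\infty$ and either $p_1\ne p_2$ or $p_1=p_2=q_2$, then
\begin{equation}\label{FB}
\|f\|_{p,q}\le c\|f\|_{\dot F^t_{p_1,q_1;\infty}}^{1-\eta}\|f\|_{\dot B^s_{p_2,q_2}}^\eta .
\end{equation}
The first case is \cite[Theorem 6.8]{KP}. The second is \cite[Theorem 6.1]{KP} combined with the embedding $\dot B^s_{p,p}\subset\dot F^s_{p,\infty}$.

Now let $A$ be elliptic of order $r$, $f\in\mathcal X$, and $g=A(D)f$. Since $\|P_{2h}g\|_p\le ch^{-r/2}\|P_hf\|_p$, we have
\begin{equation}\label{lift}
\|g\|_{\dot B^{s-r}_{p,q}}\le c\|f\|_{\dot B^s_{p,q}}.
\end{equation}
Set $A^\dagger=(A^*A)^{-1}A^*$ and define a kernel $\Theta$ by
$$\hat\Theta(\xi)=i^{-r}(-|\xi|^2)^re^{-|\xi|^2/2}A^\dagger(\xi).$$
This is a Gaussian times a smooth homogeneous function of degree $r$, so $|\Theta(x)|\le c(1+|x|)^{-n-1}$. Comparing the convolution kernels, we see that
\begin{equation}\label{repr}
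Q_hf=h^{r/2}\,\Theta_{\sqrt h}*P_{h/2}g.
\end{equation}
Together with the maximal theorem, this gives
\begin{gather}
\|f\|_{\dot B^t_{p,q}}\le c\|g\|_{\dot B^{t-r}_{p,q}}\quad(0<t<r),\label{ell1}\\
\|f\|_{\dot B^r_{p,\infty}}\le c\|g\|_p\quad(1\le p\le\infty),\qquad
\|f\|_{\dot F^r_{p,q;\infty}}\le c\|g\|_{p,q}\quad(1<p<\infty).\label{ell2}
\end{gather}

Finally, let $L(D)$ be a homogeneous operator of order $\ell\ge1$ acting on $E$-valued functions. For $e\in E\setminus\{0\}$ set
$$C_e=\{\xi\in\R^n:L(\xi)e=0\}.$$
We denote by $\kappa(L)$ the largest dimension of a subspace contained in one of the cones $C_e$. For an elliptic $A$ we take, following \cite{VS},
$$L(\xi)=\det\big(A(\xi)^*A(\xi)\big)\big(I-A(\xi)A^\dagger(\xi)\big).$$
This is a homogeneous polynomial, and $\ker L(\xi)=A(\xi)V$ for $\xi\ne0$. Hence
\begin{equation}\label{annih}
L(D)A(D)=0,\qquad \kappa(L)=m(A).
\end{equation}

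\section{Auxiliary propositions for nonnegative measures}

For a finite measure or an integrable function $\nu$, set
$$I_\nu(R)=\int_{B_R}|\hat\nu(\xi)|^2\,d\xi .$$
We first cover an algebraic set by almost flat pieces.

\begin{lem}\label{lcover}
Let $C$ be the zero set of a nonzero polynomial on $\R^n$. Let $0<\sigma<1$, $K>1$ and $\eta,\zeta>0$. There exist finitely many open sets $U_i$, unit vectors $v_i$ and numbers $\e_i\in\{K^{-1},K^{-2},\dots\}$ such that $C\cap B_1\subset\bigcup U_i$, $\sum\e_i^\eta\le\zeta$, and
$$
|(\xi-\xi')\cdot v_i|\le\sigma|\xi-\xi'|+\e_i\qquad(\xi,\xi'\in U_i).
$$
\end{lem}

\begin{proof}
At each point of $C$ some derivative $\mathcal Q$ of the polynomial (possibly of order zero) vanishes, while $\nabla\mathcal Q$ does not. Thus $C$ is covered by finitely many sets $\{\mathcal Q=0,\ \nabla\mathcal Q\ne0\}$. By the mean value theorem, each point of such a set has a relative neighborhood on which $|(\xi-\xi')\cdot v|\le\sigma|\xi-\xi'|$, where $v$ is the direction of $\nabla\mathcal Q$ at this point. Hence $C$ is covered by a sequence of sets $S_i$ having this property with some vectors $v_i$. Choose $\e_i$ with $\sum\e_i^\eta\le\zeta$, let $U_i$ be the open $\e_i/4$-neighborhood of $S_i$, and take a finite subcover of $C\cap B_1$.
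\end{proof}

If the spectrum of $u$ lies in one of these pieces, then $w=|u|^2$ is almost constant in the direction $v_i$ at all scales below $1/\e_i$. The next lemma makes use of this fact.

\begin{lem}\label{lweight}
Let $n\ge2$, let $C\subset\R^n$ be a closed cone, and let $0<\g_1<\g_2$. Assume that
\begin{equation}\label{slice}
\int_{v^\perp\cap B_R}|\hat F|^2\le c_1R^{\g_1}\|F\|_1^2\qquad(R\ge1)
\end{equation}
for all unit vectors $v$ and all nonnegative $F\in L^1$ with $\spec F\subset C+B_2$. Then there exist $K\ge4$, $\sigma\in(0,1)$ and $c_2$ with the following property. If $\e\in\{K^{-1},K^{-2},\dots\}$, $|v|=1$, and $f,w\in L^1$ are nonnegative functions such that
$$
\spec f\subset C+B_\e,\qquad \spec w\subset\{\xi\in B_2:|\xi\cdot v|\le\sigma|\xi|+\e\},
$$
then
\begin{equation}\label{weight}
\int f\sqrt w\le c_2\,\e^{-\g_2/2}I_f(\e)^{1/2}\|w\|_1^{1/2}.
\end{equation}
\end{lem}

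\begin{proof}
Set $\sigma=1/(K\sqrt n)$; the number $K$ will be chosen at the end. All constants $c$ in this proof depend only on $n$ and $c_1$. We use coordinates $x=(y,t)\in\R^{n-1}\times\R$ in which $v$ is the last basis vector.

The Poisson kernel $\Pi_a(t)=a/(\pi(a^2+t^2))$ satisfies
\begin{equation}\label{poisson}
\Pi_a*\Pi_b=\Pi_{a+b}\le2\Pi_b\quad(a\le b),\qquad \Pi_a(t+u)\le2(1+u^2/a^2)\Pi_a(t).
\end{equation}
Define
$$
W_{a,b}=w*(\Pi_a\otimes\dots\otimes\Pi_a\otimes\Pi_b),\qquad J(a)=\int fW_{a,a}^{1/2}.
$$
By \eqref{poisson}, $W_{a,b}$ changes by a bounded factor under shifts by $(y,t)$ with $|y|\le2a$, $|t|\le2b$. Fix a Schwartz function $\chi$ on $\R$ with $\hat\chi=1$ on $[-2,2]$. Since $w=w*(\chi\otimes\dots\otimes\chi)$ and $|\chi|\le c\Pi_1$, we have $w\le cW_{1,1}$.

Let $b=Ka\le1/\e$. We claim that
\begin{equation}\label{invar}
W_{a,a}\le cW_{a,b}.
\end{equation}
Indeed, the function $\Lambda=\Pi_1*\phi$ on $\R$ is comparable to $\Pi_1$ and has spectrum in $[-1,1]$. Hence $U=w*(\Lambda_a\otimes\dots\otimes\Lambda_a)$ is comparable to $W_{a,a}$. On $\spec U$ we have $|\xi_n|\le\sigma\sqrt n/a+\e\le2/b$. Thus $U$ is unchanged by convolution with $\chi_b$ in the variable $t$. This gives $U\le cW_{a,a+b}\le cW_{a,b}$, and \eqref{invar} follows.

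Next we show that
\begin{equation}\label{step}
\int fW_{a,b}^{1/2}\le cK^{\g_1/2}J(b).
\end{equation}
After a dilation we may assume that $b=1$, $a=1/K$ and $\spec f\subset C+B_1$. Fix $z=(y_0,t_0)$ and set
$$
F(x)=f(x)\phi(x-z),\qquad G(y)=\int_\R F(y,t)\,dt .
$$
Then $F\ge0$, $\spec F\subset C+B_2$ and $\|F\|_1=(f*\phi)(z)$. Since $\hat G$ is the restriction of $\hat F$ to $v^\perp$, assumption \eqref{slice} yields
$$
\|G*\phi_a\|_{L^2(\R^{n-1})}\le cK^{\g_1/2}(f*\phi)(z).
$$
Besides, by \eqref{poisson},
$$
\int_{|y-y_0|\le2}W_{a,1}(y,t_0)\,dy\le cW_{1+a,1}(z)\le cW_{1,1}(z).
$$
Let $Z=\{|y|\le1,\ |t|\le1\}$. We use the slow variation of $W_{a,1}$ first in $t$ and then in $y$, and apply the Cauchy--Schwarz inequality:
\begin{align*}
\int_{z+Z}fW_{a,1}^{1/2}&\le c\int_{|y-y_0|\le1}G(y)W_{a,1}(y,t_0)^{1/2}dy\\
&\le c\int_{|y-y_0|\le2}(G*\phi_a)(y)W_{a,1}(y,t_0)^{1/2}dy\\
&\le cK^{\g_1/2}(f*\phi)(z)\,W_{1,1}(z)^{1/2}.
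\end{align*}
Integrating in $z$ and noting that $\phi*W_{1,1}^{1/2}\le cW_{1,1}^{1/2}$ by \eqref{poisson}, we obtain \eqref{step}.

By \eqref{invar} and \eqref{step}, $J(a)\le c_3K^{\g_1/2}J(Ka)$ whenever $Ka\le1/\e$, where $c_3$ is independent of $K$. Choose $K\ge4$ so that $c_3K^{\g_1/2}\le K^{\g_2/2}$. Iteration gives
$$\int f\sqrt w\le cJ(1)\le c\,\e^{-\g_2/2}J(1/\e).$$
Finally, for $b=1/\e$,
$$
J(b)\le c\int(f*\phi_b)W_{b,b}^{1/2}\le c\|f*\phi_b\|_2\|w\|_1^{1/2}\le cI_f(\e)^{1/2}\|w\|_1^{1/2}.
$$
This proves \eqref{weight}.
\end{proof}

\begin{teo}\label{tpos}
Let $C\subset\R^n$ be the zero set of a homogeneous polynomial of positive degree, or $C=\R^n$. Assume that $C$ contains no subspace of dimension greater than $m$, and let $\g>m$. Then there exist $\delta,c>0$ such that
\begin{equation}\label{pos}
I_\nu(R)\le cR^\g\|\nu\|^2\qquad(R\ge1)
\end{equation}
for every finite nonnegative measure $\nu$ with
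\begin{equation}\label{nbhd}
\spec\nu\subset\{\xi:\dist(\xi,C)\le1+\delta|\xi|\}.
\end{equation}
\end{teo}

By dilation, the summand $1$ in \eqref{nbhd} can be replaced by any larger number; this affects only $c$.

\begin{proof}
If $C=\R^n$, then $\g>n$ and \eqref{pos} is trivial. If $n=1$ and $C=\{0\}$, we take $\delta=1/2$, and then $\spec\nu\subset B_2$. Thus we assume that $n\ge2$, $C\ne\R^n$, and that the theorem holds in dimension $n-1$. Fix $m<\g_1<\g_2<\g$.

We first verify \eqref{slice}. Let $|v_0|=1$ and $C_0=C\cap v_0^\perp$. Let $\delta_0$ be given by the inductive assumption for the cone $C_0\subset v_0^\perp$ and the exponent $\g_1$. By compactness and homogeneity, there is $\delta'\in(0,1)$ such that
$$
\xi\in v_0^\perp,\quad \dist(\xi,C)\le\delta'|\xi|\quad\Longrightarrow\quad\dist(\xi,C_0)\le\delta_0|\xi|.
$$
For $v$ close to $v_0$, take a rotation $O$ with $Ov_0=v$ and $\|O-I\|\le\delta'/2$. If $\xi\in v_0^\perp$ and $O\xi\in C+B_2$, then either $|\xi|\le4/\delta'$ or $\dist(\xi,C)\le\delta'|\xi|$. Hence the function $\xi\mapsto\hat F(O\xi)$ on $v_0^\perp$ is supported in the set where $\dist(\xi,C_0)\le4/\delta'+\delta_0|\xi|$. This function is the Fourier transform of a nonnegative function with integral $\|F\|_1$. Thus the inductive assumption gives \eqref{slice} uniformly for $v$ near $v_0$. By compactness of the sphere, \eqref{slice} holds with one constant for all $v$.

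Let $K,\sigma,c_2$ be given by Lemma \ref{lweight}. Apply Lemma \ref{lcover} with $\eta=\g-\g_2$ and with a number $\zeta$ to be specified below. Choose $\delta>0$ so that $2\delta\le\min\e_i$ and
$$\{\xi\in B_1:\dist(\xi,C)\le2\delta\}\subset\bigcup U_i.$$

Let $\nu$ satisfy \eqref{nbhd} and let $R\ge1/\delta$. Define $f$ by $\hat f(\xi)=\hat\nu(2R\xi)\hat\phi(\xi)$. Then $f$ is nonnegative and integrable, $\spec f\subset B_1\cap(C+B_{2\delta})$, and
\begin{equation}\label{resc}
I_\nu(R)\le c(2R)^n\|f\|_2^2,\qquad (2R)^nI_f(\e)\le I_\nu(2\e R).
\end{equation}
Split $\spec f$ into disjoint Borel sets $\Sigma_i\subset U_i$, and set $\hat f_i=\hat f\mathbf 1_{\Sigma_i}$. The spectrum of $w=|f_i|^2$ lies in the closure of $\Sigma_i-\Sigma_i$. Therefore Lemma \ref{lweight} applies with $\e_i$ and $v_i$, and
$$
\|f_i\|_2^2=\int f\bar f_i\le\int f\sqrt w\le c_2\,\e_i^{-\g_2/2}I_f(\e_i)^{1/2}\|f_i\|_2 .
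$$
Since $\|f\|_2^2=\sum\|f_i\|_2^2$, we get from \eqref{resc}
\begin{equation}\label{rec}
I_\nu(R)\le c_4\sum_i\e_i^{-\g_2}I_\nu(2\e_iR)\qquad(R\ge1/\delta),
\end{equation}
where $c_4$ does not depend on $\zeta$. Take $\zeta=2^{-\g}/c_4$, so that
$$c_4\sum_i\e_i^{-\g_2}(2\e_i)^\g\le1.$$
For $1\le R\le1/\delta$ inequality \eqref{pos} holds with $c=|B_{1/\delta}|$. For larger $R$ we have $1\le2\e_iR\le R/2$. Thus \eqref{rec} extends \eqref{pos}, with the same constant, from $R\le2^j/\delta$ to $R\le2^{j+1}/\delta$. The theorem follows by induction on $j$.
\end{proof}

\section{Auxiliary propositions for vector measures}

In this section $L(D)$ is a homogeneous operator of order $\ell$, $\g>\kappa(L)$ and $1\le p\le2$. Set
$$\omega(x)=(1+|x|)^{-n-1},\qquad \Omega_k(x)=2^{kn}\omega(2^kx).$$
We have $\Omega_k*\Omega_j\le c\,\Omega_k$ for $j\ge k$, and $P_h\omega$ is comparable to $\omega$ uniformly in $0<h\le1$.

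\begin{lem}\label{lheat}
There is a constant $c_0$ with the following property. Let $e\in E$, $|e|=1$, and let $\rho$ be a nonnegative measure such that $\int\omega\,d\rho<\infty$ and $L(D)(e\rho)=0$. Then
$$
\|P_\tau\rho\|_{L^p(B_1)}\le c_0\,\tau^{-\g/(2p')}\int\omega\,d\rho\qquad(0<\tau\le1).
$$
\end{lem}

\begin{proof}
We have $\spec\rho\subset C_e$. Hence the finite measure $\nu=\phi\rho$ has spectrum in $C_e+B_1$. Fix a unit vector $e_0$. The cone $C_{e_0}$ is the zero set of $|L(\xi)e_0|^2$; let $\delta$ be given for it by Theorem \ref{tpos}. If $e$ is close to $e_0$, then $\dist(\xi,C_{e_0})\le\delta|\xi|$ on $C_e$, and so $\dist(\xi,C_{e_0})\le1+\delta+\delta|\xi|$ on $C_e+B_1$. By compactness of the unit sphere of $E$, we obtain \eqref{pos} with a constant independent of $e$.

By Plancherel's theorem, $\|P_\tau\nu\|_2\le c\tau^{-\g/4}\|\nu\|$. Since $\|P_\tau\nu\|_1=\|\nu\|$, H\"older's inequality gives $\|P_\tau\nu\|_p\le c\tau^{-\g/(2p')}\|\nu\|$. It remains to note that $\|\nu\|\le c\int\omega\,d\rho$ and that $P_\tau\rho\le cP_\tau\nu+c\int\omega\,d\rho$ on $B_1$.
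\end{proof}

Let $\mu$ be a finite $E$-valued measure on $\R^n$ and let $N\in\NN$. For $k\in\ZZ$ set $u_k=P_{4^{-k}}\mu$ and
$$
G_k=\big(P_{4^{-k}-4^{-k-N-1}}|u_{k+N+1}|-|u_k|\big)+2^{-k\ell}|L(D)u_k|.
$$
The expression in parentheses is nonnegative, and
\begin{equation}\label{tele}
\|G_k\|_1=\|u_{k+N+1}\|_1-\|u_k\|_1+2^{-k\ell}\|L(D)u_k\|_1 .
\end{equation}
Note that $\|u_k\|_1$ increases with $k$ and does not exceed $\|\mu\|$.

\begin{lem}\label{llocal}
There exist a constant $c_1$ independent of $N$ and a constant $c(N)$ such that for all $\mu$, $k$ and $x$
\begin{multline}\label{local}
\Big(2^{kn}\int_{B(x,2^{-k})}|u_{k+N}|^p\Big)^{1/p}\\
\le c_12^{N\g/p'}(\Omega_k*|u_k|)(x)+c(N)(\Omega_k*G_k)(x).
\end{multline}
\end{lem}

\begin{proof}
By translation and dilation we may assume that $k=0$ and $x=0$. Set $\tau=3\cdot4^{-N-1}$ and $T=1-4^{-N-1}$. Then $u_N=P_\tau u_{N+1}$ and $u_0=P_Tu_{N+1}$.

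Suppose that for some $c_1$ and $N$ there is no suitable $c(N)$. Then there are measures $\mu^j$ for which the functions $h^j=u^j_{N+1}$ satisfy
\begin{equation}\label{contra}
1=\|P_\tau h^j\|_{L^p(B_1)}>c_12^{N\g/p'}\int\omega|P_Th^j|+j\int\omega G^j_0 .
\end{equation}
Since $P_T|h^j|\le|P_Th^j|+G_0^j$, the integrals $\int\omega|h^j|$ are bounded. Passing to a subsequence, we may assume that $h^j\to\mu_*$ and $|h^j|\to\rho$ locally in the weak-$*$ sense. Then $|\mu_*|\le\rho$ and $\int\omega\,d\rho<\infty$. The heat kernel and its derivatives are $o(\omega)$ at infinity. Hence $P_th^j\to P_t\mu_*$ and $P_t|h^j|\to P_t\rho$ locally uniformly together with derivatives, for every $t>0$. In particular, $\|P_\tau\mu_*\|_{L^p(B_1)}=1$, and so $\rho\ne0$.

By \eqref{contra}, $\int\omega G_0^j\to0$. Fatou's lemma shows that $P_T\rho=|P_T\mu_*|$ and $L(D)P_T\mu_*=0$ everywhere. The heat kernel is strictly positive, so the first equality forces $\mu_*=e\rho$ with a constant unit vector $e$. The second one gives $L(D)(e\rho)=0$, since $P_T$ is injective on tempered distributions. Thus, by Lemma \ref{lheat},
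$$1\le c\,c_02^{N\g/p'}\int\omega\,d\rho.$$
On the other hand, \eqref{contra} and Fatou's lemma imply that
$$
1\ge c_12^{N\g/p'}\int\omega P_T\rho\ge c'c_12^{N\g/p'}\int\omega\,d\rho .
$$
Here $c,c'>0$ are independent of $N$. We have a contradiction as soon as $c_1>cc_0/c'$.
\end{proof}

\section{Inequalities with differential operators}

We begin with an inequality between Besov norms.

\begin{teo}\label{tbesov}
Let $1<p_2\le\infty$, $1\le q_2\le\infty$ and $\beta p_2'>\kappa(L)$. Let $0<\l<1$ and
$$
\frac1{\bar p}=1-\l+\frac\l{p_2},\qquad\frac1{\bar q}=1-\l+\frac\l{q_2}.
$$
Then every finite measure $\mu\in\dot B^{-\beta}_{p_2,q_2}$ with $L(D)\mu=0$ satisfies
\begin{equation}\label{besov}
\|\mu\|_{\dot B^{-\l\beta}_{\bar p,\bar q}}\le c\|\mu\|^{1-\l}\|\mu\|_{\dot B^{-\beta}_{p_2,q_2}}^\l .
\end{equation}
\end{teo}

\begin{proof}
By H\"older's inequality, the case $\l>1/2$ follows from the case $\l=1/2$. So let $\l\le1/2$; then $\bar p\le2$. Set
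$$
x_k=2^{-k\l\beta}\|u_k\|_{\bar p},\qquad y_k=2^{-k\beta}\|u_k\|_{p_2},\qquad b_k=\|G_k\|_1 .
$$
The Lebesgue norms of $P_h\mu$ decrease in $h$. Therefore the Besov norms in \eqref{besov} are equivalent to $\|x\|_{\ell^{\bar q}}$ and $\|y\|_{\ell^{q_2}}$. By \eqref{tele}, $\sum b_k\le(N+1)\|\mu\|$. Since $L(D)u_k=0$, we have $\|G_k\|_{p_2}\le\|u_{k+N+1}\|_{p_2}$, and hence
$$\|G_k\|_{\bar p}\le b_k^{1-\l}\|u_{k+N+1}\|_{p_2}^\l.$$

Choose $\kappa(L)<\g<\beta p_2'$ and take the $L^{\bar p}$ norm in $x$ of both sides of \eqref{local} with $p=\bar p$. Since $1/\bar p\,'=\l/p_2'$, we obtain
$$
x_{k+N}\le c\,2^{-N\l(\beta-\g/p_2')}x_k+c(N)z_k,\qquad z_k=b_k^{1-\l}y_{k+N+1}^\l,
$$
where $c$ is independent of $N$. Fix $N$ so that the coefficient of $x_k$ is at most $1/2$. The sequence $x_k$ is bounded, because $x_k\le\|\mu\|^{1-\l}y_k^\l$. Thus iteration gives $x_k\le c\sum_{j\ge1}2^{-j}z_{k-jN}$. By the inequalities of Minkowski and H\"older,
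$$
\|x\|_{\ell^{\bar q}}\le c\|z\|_{\ell^{\bar q}}\le c\|b\|_{\ell^1}^{1-\l}\|y\|_{\ell^{q_2}}^\l .
$$
This is \eqref{besov}.
\end{proof}

For gradients of scalar functions $\kappa(L)=1$. If also $q_2=p_2$, then \eqref{besov} corresponds to the interpolation inequality of \cite{CDDD} in the range $1-\beta<1/p_2$.

Now we state the main theorem.

\begin{teo}\label{tmain}
Let $A(D)$ be a homogeneous operator of order $r\in\NN$ on $\R^n$ with constant coefficients. Let $1\le p_1,p_2,q_1,q_2\le\infty$, where $q_1=p_1$ if $p_1=1$ or $p_1=\infty$. Let $s,\theta,p$ be as in \eqref{param}, and let $0<q\le\infty$. The inequality
$$
\|f\|_{p,q}\le c\|A(D)f\|_{p_1,q_1}^{1-\theta}\|f\|_{\dot B^s_{p_2,q_2}}^\theta
$$
holds for all $f\in\mathcal X\cap\dot B^s_{p_2,q_2}$ with $A(D)f\in L^{p_1,q_1}$ if and only if $A$ is elliptic and one of the following conditions is satisfied:
\begin{enumerate}
\item[(i)] $1=p_1<p_2$, \ $(r-s)p_2'>m(A)$, and $1/q\le1-\theta+\theta/q_2$;
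\item[(ii)] $1=p_1<p_2$, \ $(r-s)p_2'\le m(A)$, and $1/q\le\theta/q_2$;
\item[(iii)] $1<p_1\ne p_2$ and $1/q\le(1-\theta)/q_1+\theta/q_2$;
\item[(iv)] $p_1=p_2$ and $1/q\le(1-\theta)/q_1+\theta/p$, the inequality being strict if $q_1\ne p$ and $q_2>p$.
\end{enumerate}
For $p_1=1$ one may allow $A(D)f$ to be a finite measure. The conditions are necessary already for Schwartz functions.
\end{teo}

\begin{proof}
\emph{Sufficiency.} Recall that the spaces $L^{p,q}$ increase with $q$. Set $g=A(D)f$.

In case (i) we apply Theorem \ref{tbesov} to $g$ with $\beta=r-s$ and $\l=\theta/2$. This is possible by \eqref{annih}, and $\l\beta=r/2$. Using \eqref{ell1} and \eqref{lift}, we get
$$
\|f\|_{\dot B^{r/2}_{\bar p,\bar q}}\le c\|g\|_1^{1-\l}\|f\|_{\dot B^s_{p_2,q_2}}^\l .
$$
We insert this into \eqref{BB}, taken with $t=r/2$ and with $(\bar p,\bar q)$ in place of $(p_1,q_1)$. Here $\bar p<p_2$ and $(1-\eta)(1-\l)=1-\theta$. Thus we obtain \eqref{main} with $1/q=1-\theta+\theta/q_2$.

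Case (ii), and case (iii) with $p_1=\infty$, follow from \eqref{BB} and \eqref{ell2}. Case (iii) with $p_1<\infty$ follows from \eqref{FB} and \eqref{ell2}.

Consider case (iv), and set $X=\|g\|_{p,q_1}$, $Y=\|f\|_{\dot B^s_{p,q_2}}$. If $1<p<\infty$ and $q_2\le p$, we use \eqref{FB}, \eqref{ell2} and the embedding $\dot B^s_{p,q_2}\subset\dot B^s_{p,p}$. Otherwise either $q_1=p$, and then we may take $q=p$, or $1<p<\infty$ and the inequality in (iv) is strict. In both situations $L^{p,q}$ is normable, and $1/q\le(1-\l)/q_1+\l/p$ for $\l=\theta\pm\e$ with a small $\e>0$. We have $\|Q_hf\|_{p,q_1}\le ch^{r/2}X$ by \eqref{repr}, and $\|Q_hf\|_p\le ch^{s/2}Y$. We may assume that $XY\ne0$, since otherwise $f=0$. With $h_0=(Y/X)^{2/(r-s)}$, H\"older's inequality gives
$$
\|Q_hf\|_{p,q}\le cX^{1-\theta}Y^\theta\min\{h/h_0,\,h_0/h\}^{\e(r-s)/2}.
$$
Integrating with respect to $dh/h$, we obtain \eqref{main}.

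\smallskip
\emph{Necessity.} Assume that \eqref{main} holds for Schwartz functions. Let $H$ be a subspace of dimension $d\ge1$, and let $A_H(D)$ be the operator on $H$ with symbol $A|_H$. Then \eqref{main} holds on $H$ for $A_H$. Indeed, let $F$ be a Schwartz function on $H$, and set $f(x)=F(x')\chi(x''/T)$, where $x'\in H$, $x''\in H^\perp$, and $\chi\in C_0^\infty$ equals $1$ near the origin. As $T\to\infty$,
\begin{gather*}
\|f\|_{p,q}\ge cT^{(n-d)/p}\|F\|_{p,q},\qquad
\|f\|_{\dot B^s_{p_2,q_2}}\le cT^{(n-d)/p_2}\|F\|_{\dot B^s_{p_2,q_2}},\\
\|A(D)f\|_{p_1,q_1}\le cT^{(n-d)/p_1}\big(\|A_H(D)F\|_{p_1,q_1}+O(1/T)\big).
\end{gather*}
By \eqref{param}, the powers of $T$ cancel, and our claim follows.

Take $H=\R\xi$ and $F=uv$, where $v\in V\setminus\{0\}$ and $u$ is scalar. If $A(\xi)v=0$, we get a contradiction. Thus $A$ is elliptic. Moreover, we obtain the inequality
\begin{equation}\label{oned}
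\|u\|_{p,q}\le c\|u^{(r)}\|_{p_1,q_1}^{1-\theta}\|u\|_{\dot B^s_{p_2,q_2}}^\theta\qquad\text{on }\R.
\end{equation}

Fix an integer $M>|s|/2$. We shall use the following consequence of Young's inequality for sequences. If $F=\sum F_k$ is a finite sum and
\begin{equation}\label{atoms}
\|P_hF_k\|_{p_2}\le2^{-ks}y_k\min\{1,(4^kh)^{-M}\},
\end{equation}
then $\|F\|_{\dot B^s_{p_2,q_2}}\le c\|y\|_{\ell^{q_2}}$.

Let $\psi$ be the derivative of order $2M$ of a nonzero function in $C_0^\infty(0,1)$. For finitely many $j\in\ZZ$, choose integers $k_j\ge-j$, numbers $a_j>0$, and disjoint intervals of lengths $2^j$. Divide the $j$th interval into intervals of length $2^{-k_j}$, and place on each of them a translate of $a_j2^{-j/p}\psi(2^{k_j}x)$. Let $u$ be the sum of all these functions. Set $\tau=(1/p_1-1/p_2)/(r-s)$, so that $1/p_1-1/p=r\tau$ and $1/p_2-1/p=s\tau$. Since the supports are disjoint,
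$$
\|u\|_{p,q}\ge c\|a_j\|_{\ell^q},\qquad \|u^{(r)}\|_{p_1,q_1}\le c\|a_j2^{r(k_j+j\tau)}\|_{\ell^{q_1}}.
$$
Grouping the terms with $k_j=k$, we get \eqref{atoms} with
$$y_k=c\|a_j2^{s(k+j\tau)}\|_{\ell^{p_2}(\{j:\,k_j=k\})}.$$
We make three choices of the parameters in \eqref{oned}, and let $N\to\infty$ in each.

If $p_1\ne p_2$, take $a_j=1$ and $k_j=\lceil-j\tau\rceil$ for $N$ indices $j$ such that $j(1-\tau)\ge0$ and the $k_j$ are distinct. We get
\begin{equation}\label{nec}
1/q\le(1-\theta)/q_1+\theta/q_2 .
\end{equation}
This is the condition in (i) and (iii).

If $p_1=p_2$, take $a_j=1$ and $k_j=0$ for $1\le j\le N$. We get $1/q\le(1-\theta)/q_1+\theta/p$.

Suppose that equality holds here and that $\delta=1/q_1-1/p\ne0$. Take $N$ integers $k$ with $k\delta\le0$, and set $n_k=\lceil2^{-k(r-s)/\delta}\rceil$. For each such $k$ choose $n_k$ new large indices $j$, and set $k_j=k$, $a_j=n_k^{-1/q}$ for them. The numbers
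$$2^{kr}n_k^{1/q_1-1/q}=2^{kr}n_k^{\theta\delta},\qquad 2^{ks}n_k^{1/p-1/q}=2^{ks}n_k^{-(1-\theta)\delta}$$
are bounded, and $\|a_j\|_{\ell^q}=N^{1/q}$. Thus \eqref{nec} holds again, which means that $q_2\le p$. This proves the necessity in (iv).

It remains to consider the case $1=p_1<p_2$, $\beta:=(r-s)p_2'\le m:=m(A)$. Note that $\beta/p'=r$. Choose a subspace $H$ of dimension $m$ and a vector $e\ne0$ which belongs to $A(\xi)V$ for all $\xi\in H\setminus\{0\}$. Let $\nu$ be a probability measure on $H$ with compact support $S$ such that $\nu(B(x,t))$ is comparable to $t^{m-\beta}$ for $x\in S$ and $0<t\le1$. We can take a product of Cantor measures, or a point mass if $\beta=m$. Let $\hat\chi\in C_0^\infty(H)$ be real, even, and equal to $1$ on $B_1$. Set
$$
\hat\Psi(\xi)=i^{-r}\big(\hat\chi(\xi)-\hat\chi(2\xi)\big)A^\dagger(\xi)e,\qquad
F_k=2^{-kr}\Psi_{2^{-k}}*\nu,\qquad F=\sum_{k=1}^NF_k .
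$$
Then $F$ is a $V$-valued Schwartz function, and
$$A_H(D)F=e\,(\chi_{2^{-N}}-\chi)*\nu.$$
Hence $\|A_H(D)F\|_1\le c$. For any Schwartz function $\Phi$ and $k\ge0$, the norms of $\Phi_{2^{-k}}*\nu$ in $L^1$ and $L^\infty$ are $O(1)$ and $O(2^{k\beta})$. So its norm in $L^{p_2}$ is $O(2^{k(r-s)})$. We apply this to $\Psi$ and to $\Delta^{-M}\Psi$, and obtain \eqref{atoms} with $y_k=c$ for $1\le k\le N$. Thus $\|F\|_{\dot B^s_{p_2,q_2}}\le cN^{1/q_2}$.

On the other hand, for $1\le k\le N$,
$$
\big(A_H(D)\phi_{2^{-k}}\big)*F=e\,(\phi_{2^{-k}}*\nu-\phi_{2^{-k}}*\chi*\nu).
$$
The function $\phi_{2^{-k}}*\nu$ is at least $c2^{k\beta}$ on the $2^{-k}$-neighborhood of $S$, and this neighborhood has measure at least $c2^{-k\beta}$. The last convolution is bounded by $\|\chi\|_\infty$. The kernel on the left has $L^1$ norm $O(2^{kr})$. Therefore
$$
F^{**}(c2^{-k\beta})\ge c2^{k(\beta-r)}=c2^{k\beta/p}\qquad(k_0\le k\le N),
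$$
with $k_0$ independent of $N$. Since $1<p<\infty$, it follows that $\|F\|_{p,q}\ge c(N-k_0)^{1/q}$. Now \eqref{main} on $H$ gives $1/q\le\theta/q_2$. The proof is complete.
\end{proof}

\begin{rem}
For the full derivative of order $r$, for $(D_1^r,\dots,D_n^r)$ and for the symmetric gradient, a nonzero vector lies in $A(\xi)V$ for only finitely many directions $\xi$. Hence $m(A)=1$, and the condition $(r-s)p_2'>m(A)$ is always satisfied. For the Laplacian $m(A)=n$. For the Hodge system $(d,d^*)$ on $k$-forms, $1\le k\le n-1$, we have $m(A)=\max\{k,n-k\}+1$. Thus for this system \eqref{ledouxA} holds exactly when $p<1+1/\max\{k,n-k\}$.
\end{rem}

\begin{rem}
The assumption that $q_1=1$ for $p_1=1$ cannot be dropped. Let $u\ne0$ be a compactly supported spline with $2M$ vanishing moments such that $u^{(r)}$ is a finite combination of point masses. Convolve it with $N^{-1}\sum_{j=1}^N\chi_{2^{-j}}$, where $\chi\in C_0^\infty(1,2)$ and $\int\chi=1$. The resulting functions tend to $u$ in $L^1$ and are bounded in $\dot B^s_{p_2,q_2}$. Their derivatives of order $r$ have $L^{1,q_1}$ quasinorms $O(N^{1/q_1-1})$. Hence \eqref{oned} fails for every $q$ if $p_1=1<q_1$.
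\end{rem}

\section{Dimension of measures with differential constraints}

We denote by $\mathcal H^d$ the Hausdorff measure.

\begin{teo}\label{tdim}
Let $\mathcal L$ be a linear differential operator with constant coefficients, of order $\ell\ge1$, with principal part $L(D)$. Let $\mu$ be an $E$-valued Radon measure on an open set $U\subset\R^n$ such that $\mathcal L\mu=0$. If $0<d<n-\kappa(L)$, then $|\mu|(S)=0$ for every Borel set $S\subset U$ with $\mathcal H^d(S)=0$.
\end{teo}

\begin{proof}
Suppose that $|\mu|(S)>0$. We may assume that $S$ is compact. Multiplying $\mu$ by a cutoff function equal to $1$ near $S$, we get a finite measure on $\R^n$, again denoted by $\mu$. For this measure $L(D)\mu$ is a sum of derivatives of finite measures of orders less than $\ell$. Hence $2^{-k\ell}\|L(D)u_k\|_1\le c2^{-k}$ for $k\ge0$. By \eqref{tele}, for every $N$ the numbers $b_k=\|G_k\|_1$ satisfy $\sum_{k\ge0}b_k<\infty$.

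By the Besicovitch differentiation theorem, $|\mu|$-almost every $x$ is a Lebesgue point of $d\mu/d|\mu|$ with respect to $|\mu|$ and centered balls. The heat kernel is a superposition of characteristic functions of such balls. At a point of the support, the balls with radii larger than a fixed number contribute $o(P_h|\mu|(x))$ as $h\to0$. Therefore $|u_k(x)|/P_{4^{-k}}|\mu|(x)\to1$ for $|\mu|$-almost all $x$. Passing to a compact subset of $S$ of positive measure, we may assume that
\begin{equation}\label{egorov}
P_{4^{-k}}|\mu|(x)\le2|u_k(x)|\qquad(x\in S,\ k\ge k_0).
\end{equation}

Fix $\kappa(L)<\g<n-d$. For a bounded function $w\ge0$ set
$$W_k=\Omega_k*w,\qquad J_k=\int|u_k|W_k^{1/2}.$$
The mean value of $W_{k+N}$ over $B(x,2^{-k})$ is at most $cW_k(x)$. Also, $\Omega_k*W_k^{1/2}\le c(\Omega_k*W_k)^{1/2}\le cW_k^{1/2}$. We write $J_{k+N}$ as an integral of mean values over the balls $B(x,2^{-k})$, and apply the Cauchy--Schwarz inequality and \eqref{local} with $p=2$. This gives
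\begin{equation}\label{Jrec}
J_{k+N}\le c_22^{N\g/2}J_k+c(N)b_k\|W_k\|_\infty^{1/2},
\end{equation}
where $c_2$ is independent of $N$. Fix $N$ so that $c_22^{N(\g-n+d)/2}\le1/2$.

Let $i_0\ge\max\{k_0,1\}$. Since $\mathcal H^d(S)=0$, there is a finite cover of $S$ by half-open dyadic cubes $Q$ whose side lengths $l(Q)$ satisfy $\sum l(Q)^d<2^{-i_0d}$. Among all covers by dyadic cubes not smaller than the smallest cube of this cover, choose one with the least sum. Its cubes meet $S$ and have sides less than $2^{-i_0}$. By minimality,
\begin{equation}\label{pack}
\sum_{Q\subset Q'}l(Q)^d\le l(Q')^d\quad\text{for every dyadic cube }Q'.
\end{equation}

For $i>i_0$, let $S_i$ be the union of the cubes of this cover with side $2^{1-i}$, and take $w=\mathbf 1_{S_i}$. By \eqref{pack}, $|S_i\cap B(x,t)|\le ct^d2^{-i(n-d)}$ for $t\ge2^{-i}$. Hence
$$\|W_k\|_\infty\le c2^{-(i-k)(n-d)}\qquad(k\le i).$$
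Thus the numbers $\tilde J_k=2^{(i-k)(n-d)/2}J_k$, $k\le i$, do not exceed $c\|\mu\|$. By \eqref{Jrec}, $\tilde J_{k+N}\le\tilde J_k/2+cb_k$ for $k+N\le i$. It follows that
$$
J_i\le\e_i:=c\sum_{1\le j\le i/N}2^{-j}b_{i-jN}+c2^{-i/N}\|\mu\|.
$$
The numbers $\e_i$ do not depend on the cover, and $\sum\e_i<\infty$.

Let $Q$ be one of the cubes forming $S_i$, and let $x\in Q\cap S$. By \eqref{egorov},
$$
|\mu|(Q)\le c|Q|\,|u_{i-1}(x)|\le c|Q|\,(\Omega_i*|u_i|)(x)\le c\int_Q\Omega_i*|u_i| .
$$
Summing over $Q$ and using $W_i\le c$, we get $|\mu|(S_i)\le c\int|u_i|W_i\le cJ_i$. Therefore $|\mu|(S)\le c\sum_{i>i_0}\e_i$. Letting $i_0\to\infty$, we arrive at a contradiction.
\end{proof}

\begin{rem}
Theorem \ref{tdim} says that the lower Hausdorff dimension of $\mu$ is at least $n-\kappa(L)$. This number is denoted by $\ell^*_{\mathcal A}$ in \cite{ADHR}, so we obtain Conjecture 1.6 of that paper. As noted there, the bound is attained for homogeneous operators: if $H\subset C_e$, then $L(D)$ annihilates the product of $e$ and the Lebesgue measure on $H^\perp$. A stronger form of the conjecture, also mentioned in \cite{ADHR}, asserts that $|\mu|$ is absolutely continuous with respect to $\mathcal H^{n-\kappa(L)}$. We do not prove this endpoint statement. It is not needed for Theorem \ref{tmain}, where the limiting case $(r-s)p_2'=m(A)$ is settled by (ii).
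\end{rem}

\begin{thebibliography}{99}

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{Ay} R. Ayoush, \emph{On finite configurations in the spectra of singular measures}, Math. Z. 304 (2023).

\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. 37 (2021), 1225--1246.

\bibitem{BKO} J. Byeon, H. Kim and J. Oh, \emph{Interpolation inequalities in function spaces of Sobolev--Lorentz type}, arXiv:2109.07518.

\bibitem{Chen} J. Chen, \emph{Fractional and anisotropic Gagliardo--Nirenberg inequalities with applications}, arXiv:2608.27841.

\bibitem{CDDD} A. Cohen, W. Dahmen, I. Daubechies and R. DeVore, \emph{Harmonic analysis of the space BV}, Rev. Mat. Iberoam. 19 (2003), 235--263.

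\bibitem{CDPX} A. Cohen, R. DeVore, P. Petrushev and H. Xu, \emph{Nonlinear approximation and the space $BV(\R^2)$}, Amer. J. Math. 121 (1999), 587--628.

\bibitem{CMO} A. Cohen, Y. Meyer and F. Oru, \emph{Improved Sobolev embedding theorem}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique, 1997--1998.

\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, \emph{Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality}, arXiv:2609.34573.

\bibitem{Guth} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem{KP} V.I. Kolyada and F.J. P\'erez L\'azaro, \emph{On Gagliardo--Nirenberg type inequalities}, J. Fourier Anal. Appl. 20 (2014), 577--607. Numbering as in arXiv:1211.1315.

\bibitem{Led} M. Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. 10 (2003), 659--669.

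\bibitem{Orn} D. Ornstein, \emph{A non-inequality for differential operators in the $L_1$ norm}, Arch. Rational Mech. Anal. 11 (1962), 40--49.

\bibitem{RW} M. Roginskaya and M. Wojciechowski, \emph{Singularity of vector valued measures in terms of Fourier transform}, J. Fourier Anal. Appl. 12 (2006), 213--223.

\bibitem{SS} D. Spector and D. Stolyarov, \emph{On dimension stable spaces of measures}, arXiv:2405.10728.

\bibitem{St1} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. 213 (2022), 844--889.

\bibitem{St2} D. Stolyarov, \emph{Dimension estimates for vectorial measures with restricted spectrum}, arXiv:2010.14961.

\bibitem{St3} D. Stolyarov, \emph{Anisotropic Bourgain--Brezis inequalities}, arXiv:2608.21135.

\bibitem{VS} J. Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. 15 (2013), 877--921.

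\end{thebibliography}

\end{document}
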